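\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\stackrel{\mathcal{D}}{\longrightarrow}}
\renewcommand{\d}{\mathrm{d}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Longest increasing subsequences of heavy-tailed random walks, and their limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_n$ be the length of the longest increasing subsequence of the first $n$ points of a random walk. For strictly stable steps of index $\alpha\in(0,2)$ with two heavy tails we prove that $L_n/n^\theta$ has a nondegenerate limit law for some $\theta<\min\{1,1/\alpha\}$. In the whole domain of attraction, $\E L_n$ is regularly varying with index $\theta$, and $L_n/\E L_n$ converges in distribution to a functional of the stable process. We also prove a limit theorem for the ultra-fat tailed walk, which answers a question of Pemantle and Peres.

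\noindent
\textit{Keywords:} Longest increasing subsequence; Random walk; Stable process; Scaling limit; Separable permutation \\
\noindent \textit{MSC 60G50, MSC 60F05, MSC 60G52}
\end{abstract}

\section{Introduction} \label{sect:intro}

Let $S_0=0,S_1,S_2,\ldots$ be a random walk on the line with i.i.d.~steps, and put
\[
L_n=\max\{k:\ S_{i_1}<\ldots<S_{i_k}\ \text{ for some } 0\le i_1<\ldots<i_k<n\}.
\]
Let $X=(X_t)_{t\ge0}$ be a strictly stable L\'evy process of index $\alpha\in(0,2)$, with jumps of both signs. We consider walks for which
\begin{equation} \label{eq:doa}
S_n/b_n\dto X_1
\end{equation}
with some $b_n>0$. The special case $S_n=X_n$ is the \emph{stable walk}.

For centered steps with finite variance, Angel, Balka and Peres \cite{ABP} showed that $L_n=n^{1/2+o(1)}$. Pemantle and Peres \cite{PP} discovered that heavy tails change the exponent. For the symmetric ultra-fat tailed walk, in which the largest of any set of steps outweighs all the others, they proved that $n^{0.690}\le L_n\le n^{0.815}$ with probability tending to 1. They also showed that $\E L_n\ge cn^{0.690}$ for symmetric stable walks of small index. They asked whether $\log L_n/\log n$ converges.

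Beyond these bounds, our knowledge of the heavy-tailed case comes from simulations. Mendon\c{c}a \cite{M17,M20} and Mendon\c{c}a, Schawe and Hartmann \cite{MSH} proposed that $\E L_n$ grows like a power of $n$, and that $L_n/\E L_n$ has a nondegenerate limit law. Mendon\c{c}a and Freire \cite{MF} recently studied weakly increasing subsequences of lattice walks. Both \cite{MSH} and \cite{MF} consider a logarithmic correction at $\alpha=3/2$. The closest limit theorem we know is that of Adhikari et al.~\cite{ABBDS} for permutations sampled from the Brownian separable permuton. They suggest the recursive separable permutations of F\'eray and Rivera-Lopez \cite{FRL} as a further problem.

In Section \ref{sect:order} we determine the order of growth for the stable walk. Theorem \ref{th:order} gives an exponent $\theta$ such that $\E L_n$ lies between two constant multiples of $n^\theta$, and Theorem \ref{th:strict} shows that $\theta<\min\{1,1/\alpha\}$.

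Section \ref{sect:limit} contains the main results. By Theorem \ref{th:stable}, for the stable walk
\[
L_n/n^\theta\dto \kappa_0W,
\]
where $\kappa_0>0$, and $W$ is a positive, nonconstant functional of $X$ with mean 1. By Theorem \ref{th:doa}, $L_n/\E L_n\dto W$ for every walk satisfying (\ref{eq:doa}). Section \ref{sect:ultra} treats the ultra-fat tailed walk and the recursive separable permutations, which have the same law. There we prove the corresponding limit theorem, and we lower the bound $0.815$ to $3/4$. We do not obtain closed formulas for the exponents.

\section{The order of growth} \label{sect:order}

Put $m(n)=\E L_n$. Unless stated otherwise, the walk is the stable walk. Positive constants $c,C$ may change from line to line.

\subsection{Scores and their concatenation}

Let $\rho=\p\{X_1>0\}$, $\beta=\max\{0,1-1/\alpha\}$ and $X^*=\sup_{t\le1}|X_t|$. As $X$ jumps in both directions, we have $\beta<\rho<1$, the density $f$ of $X_1$ is bounded, and
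\begin{equation} \label{eq:stable}
f(x)\ge c(1+|x|)^{-1-\alpha},\qquad
\p\Big\{\inf_{s\le t}X_s>-1\Big\}\ge ct^{\rho-1},\quad t\ge1;
\end{equation}
see \cite[Chapter 2]{Z} and \cite[Chapter VIII]{B}. Pemantle and Peres \cite{PP} observed that for any walk
\begin{equation} \label{eq:nbu}
\p\{L_n\ge j+k\}\le\p\{L_n\ge j\}\,\p\{L_n\ge k\},
\end{equation}
as one sees by stopping when length $j$ is first reached. With Markov's inequality this gives
\begin{equation} \label{eq:mom}
\|L_n\|_r\le C_r\,m(n),\qquad r\ge1.
\end{equation}
Clearly $m$ is nondecreasing and subadditive.

To join subsequences from different time intervals we have to record their heights. A \emph{window} is a compact interval $I=[a,b]$. The \emph{trace} $\cN$ is the closed $1$-neighborhood of $\{X_t:0\le t\le1\}$. A \emph{score} is a random function $A\ge0$ of the window, defined jointly with the path $(X_t)_{t\le1}$, such that
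\begin{itemize}
\item[(i)] $A(I)\le A(I')$ for $I\subset I'$;
\item[(ii)] $A([a,b])\le A([a,y])+A([y,b])$ for $a\le y\le b$;
\item[(iii)] $A(I)=0$ if $I\cap\cN=\emptyset$.
\end{itemize}
It may depend on additional randomness. We assume joint measurability, and complete the probability spaces so that the suprema below are measurable. By (ii) and (iii), if $\cN\subset(-\infty,y)$, then replacing $[a,b]$ by $[a\wedge y,b\wedge y]$ does not decrease $A$. We call this, and its mirror image, \emph{clipping}.

For any random function of the window write $|A|=\sup_I|A(I)|$ and $\|A\|_r=(\E|A|^r)^{1/r}$. Let $\omega_A(\eta)$ be the supremum of $A$ over windows of length at most $\eta$. A random variable $\zeta\ge0$ defines the score $[\zeta](I)=\zeta\one\{I\cap\cN\ne\emptyset\}$. Sums and maxima of scores on the same path are scores.

Take $n$ independent copies of a path with its score, called \emph{blocks}, and join the paths to form $(X_t)_{t\le n}$. Let $A_i$ be the score of block $i$, and $\cN_i$ its trace shifted by $X_{i-1}$. Given \emph{cuts} $h_0\le\ldots\le h_n$, block $i$ receives the window $I_i=[h_{i-1},h_i]-X_{i-1}$ and \emph{contributes} $A_i(I_i)$. Define
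\[
T_nA(I)=\sup\Big\{\sum_{i=1}^nA_i(I_i):\ h_0\le\ldots\le h_n\ \text{ in } n^{1/\alpha}I\Big\}.
\]
This is a score on the path $(n^{-1/\alpha}X_{nt})_{t\le1}$. Several scores on the same path are always copied jointly. The map $T_n$ is monotone, subadditive and positively homogeneous, and $T_{nk}=T_nT_k$. The total $|T_nA|$ does not decrease when blocks are added. For the score
\[
G([a,b])=\one\{a<0\le b\}
\]
we have $|T_nG|=L_n$.

\subsection{Three estimates}

\begin{lemma} \label{lemma:record}
Under (\ref{eq:doa}) there is a $c>0$ such that $\liminf_{k\to\infty}m(nk)/m(k)\ge cn^\rho$ for every $n$. For the stable walk, $m(nk)\ge cn^\rho m(k)$ for all $n,k$.
\end{lemma}

\begin{proof}
Let $v(N)$ be the expected number of strict upper record times in $[0,N)$, counting time 0. By duality and the Sparre Andersen identity \cite[XII.7]{F}, the probabilities of a record at time $j$ have generating function $\exp\sum_{j\ge1}s^j\p\{S_j>0\}/j$. Since $\p\{S_j>0\}\to\rho$, Karamata's theorem shows that $v$ is regularly varying with index $\rho$. For the stable walk $v(N)\sim N^\rho/\Gamma(1+\rho)$.

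Put $\tau_1=0$, and let $\tau_{j+1}$ be the first record time not smaller than $\tau_j+2k$. Let $\nu$ be the number of $j$ with $\tau_j<nk$. The intervals $[\tau_j,\tau_j+2k)$ cover the record times, so $v(nk)\le v(2k)\,\E\nu$. In the $j$th interval take a longest increasing subsequence among the points not below $S_{\tau_j}$. By (\ref{eq:mom}) and the tightness of $\max_{i<k}|S_i|/b_k$, for large $D$ its conditional expected length is at least
\[
\p\{S_k>Db_k\}\,\E\Big(L_k;\ \max_{i<k}|S_i|\le Db_k\Big)\ge c\,m(k).
\]
This holds for large $k$, and for all $k$ in the stable case. These subsequences can be joined, whence $3m(nk)\ge m(nk+2k)\ge c\,m(k)v(nk)/v(2k)$.
\end{proof}

Put $\eps_0=(\rho-\beta)/4$ and $\gamma=\beta+3\eps_0<\rho$. Fix $r_0\ge1+1/\eps_0$ such that $r_0\rho>1+1/\alpha$. As in \cite{ABP}, we need to count the visits to a narrow strip. Let $H_n$ be the largest number of the sets $\cN_1,\ldots,\cN_n$ that meet one interval of unit length.

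\begin{lemma} \label{lemma:visits}
For every $s\ge1$ we have $\|H_n\|_s\le C_sn^{\beta+\eps_0}$.
\end{lemma}

\begin{proof}
For an integer $y$ let $F_{i,y}$ be the event that $X$ visits $(y-4,y+4)$ during $[i-1,i]$. Choose $D$ with $\p\{X^*\le D\}\ge1/2$. By the strong Markov property, for $j<i$
\[
\p\{F_{i,y}\mid X_t,\,t\le j\}\le2\,\p\{|X_i-y|\le D+4\mid X_j\}\le C(i-j)^{-1/\alpha}.
\]
The first inequality with $j=0$ also gives $\sum_y\p\{F_{i,y}\}\le C$. Thus for integer $s$
\[
\E H_n^s\le\sum_y\E\Big(\sum_{i\le n}\one_{F_{i,y}}\Big)^s\le C_s\,n\Big(1+\sum_{i\le n}i^{-1/\alpha}\Big)^{s-1}.
\]
So $\|H_n\|_s\le C_sn^{\beta+1/s}\log(2n)$, and it is enough to consider large $s$.
\end{proof}

With $\lambda$ denoting Lebesgue measure, put
\[
U_D(I)=\one\{|X_1|\le D\}\,\lambda(I\cap[-D,D]).
\]
Although (iii) may fail for $U_D$, the definition of $T_nU_D$ makes sense. Let $u_D(n)=\E|T_nU_D|$.

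\begin{lemma} \label{lemma:average}
For each $D\ge1$ there is a $c_D>0$ such that, for all scores $A$, all $n$ and all $s\ge1$,
\[
\|T_{3n}A\|_s\ge c_D\,\E(|A|;\,X^*\le D)\,\|T_nU_D\|_s.
\]
\end{lemma}

\begin{proof}
Consider three blocks, a window $I\subset[-D,D]$, and $I'=3^{1/\alpha}I$. Using only the middle block, whose increment we denote by $\xi$, we get
\[
\E(T_3A(I)\mid X_3=x)\ge\frac1{\sup f}\,\E\int A_2(I'-y)f(y)f(x-y-\xi)\,\d y.
\]
Let $|x|\le3^{1/\alpha}D$, and suppose that the middle block stays within $D$ of its starting point. Then the integrand vanishes outside a fixed compact set, on which both densities are bounded below. Tiling the line by translates of $I'$ and using (ii), we have $\int A_2(I'-y)\,\d y\ge\lambda(I')|A_2|$. Hence, for every window $I$, the conditional expectation of $T_3A(I)$ given its rescaled increment is at least $c_D\E(|A|;X^*\le D)U_D(I)$.

Now write $T_{3n}A=T_n(T_3A)$ and condition on $X_3,X_6,\ldots,X_{3n}$. The conditional expectation of a supremum over cuts is at least the supremum of the conditional expectations. Conditioning does not increase the $L^s$ norm, so the lemma follows.
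\end{proof}

\subsection{The exponent}

\begin{theorem} \label{th:order}
There is a $\theta\in[\rho,1]$ such that $cn^\theta\le\E L_n\le Cn^\theta$. Moreover, for each $r\ge r_0$ there is a $\Gamma_r\ge1$ such that, for all scores $A$ and all $n$,
\begin{equation} \label{eq:opbound}
\|T_nA\|_r\le\Gamma_r\,n^\theta\|A\|_r.
\end{equation}
\end{theorem}

\begin{proof}
The proof rests on an inequality of Lasota--Yorke type \cite{LY}. We claim that for every large $M$ there are $D$ and $C_M$ such that, whenever $\|A\|_r\le1$,
\begin{equation} \label{eq:LY}
T_MA\le[\zeta]+C_MU_D\quad\text{for some $\zeta$ with }\ \|\zeta\|_r\le M^\gamma.
\end{equation}
Put $z=M^{\eps_0}$, and separate the sum of the large terms, $Y=\sum_{i\le M}|A_i|\one\{|A_i|>z\}$. Rosenthal's inequality for nonnegative variables \cite{R} gives
\[
\|Y\|_r\le C(M^{1/r}+Mz^{1-r})\le CM^{\eps_0}.
\]
The other blocks contribute at most $z$ times the number of $\cN_i$ meeting $M^{1/\alpha}I$. If the rescaled path has $X^*\le D-1$, this number is at most $H_M(1+M^{1/\alpha}U_D(I))$. As $H_M\le M$, the first part of (\ref{eq:LY}) holds with $C_M=zM^{1+1/\alpha}$ and
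\[
\zeta=Y+zH_M+zM\one\{X^*>D-1\}.
\]
For $D$ large, Lemma \ref{lemma:visits} gives $\|\zeta\|_r\le CM^{\beta+2\eps_0}+1$. This proves the claim.

Let $\mu(n)\le n$ be the supremum of $\|T_nA\|_r$ over all scores with $\|A\|_r\le1$. Lemma \ref{lemma:average} for $G$, together with (\ref{eq:mom}), gives $\|T_nU_D\|_r\le C_Dm(n)$. Applying $T_n$ to (\ref{eq:LY}) we obtain
\[
\mu(Mn)\le M^\gamma\mu(n)+C_M'\,m(n).
\]
By Lemma \ref{lemma:record} we can fix $M$ such that $m(Mn)\ge2M^\gamma m(n)$ for all $n$. Then $\mu/m$ is bounded along the powers of $M$. By monotonicity and subadditivity, $\mu(n)\le Cm(n)$ for all $n$. In particular,
\begin{equation} \label{eq:sub}
m(nk)\le\mu(n)\|L_k\|_r\le Cm(n)m(k).
\end{equation}

Next apply $T_n$ to (\ref{eq:LY}) with $A=G$, and take expectations:
\[
cM^\rho m(n)\le m(Mn)\le CM^\gamma m(n)+C_Mu_D(n).
\]
Here $c$ and $C$ do not depend on $M$. Choosing $M$ large, we find that
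\begin{equation} \label{eq:u}
u_D(n)\ge c\,m(n)
\end{equation}
for some $D$, and hence for all larger $D$. Lemma \ref{lemma:average} for $T_kG$ and (\ref{eq:mom}) now give
\begin{equation} \label{eq:super}
3m(nk)\ge m(3nk)\ge c\,m(n)m(k).
\end{equation}
By (\ref{eq:sub}), (\ref{eq:super}) and Fekete's lemma, $\log_2m(2^j)=\theta j+O(1)$ for some $\theta$. Monotonicity extends this to all $n$, and $\rho\le\theta\le1$ by Lemma \ref{lemma:record}.
\end{proof}

From now on $r\ge r_0$ is fixed but arbitrary. Put
\[
R_n=n^{-\theta}T_n,\qquad\kappa(A)=\limsup_{n\to\infty}\E|R_nA|.
\]
The functional $\kappa$ is monotone, subadditive and positively homogeneous. By (\ref{eq:opbound}) and the monotonicity of $\E|T_nA|$ in $n$,
\begin{equation} \label{eq:kappa}
\kappa(A)\le\Gamma_r\|A\|_r,\qquad\kappa(R_kA)=\kappa(A).
\end{equation}
Call $A$ \emph{$K$-regular} if $\|A\|_{2r}\le K$ and $\E|A|\ge1/K$. By (\ref{eq:opbound}), Lemma \ref{lemma:average} and (\ref{eq:u}), all the scores $R_nA$ are then $K'$-regular, where $K'$ depends only on $K$. In particular $1/K'\le\kappa(A)\le K'$.

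\begin{lemma} \label{lemma:modulus}
Given $K$ and $\eps>0$, there is an $\eta>0$ such that $\|\omega_{R_nA}(\eta)\|_r\le\eps$ for all large $n$, uniformly over $K$-regular scores $A$.
\end{lemma}

\begin{proof}
For $n\ge M$, cover the $n$ blocks by $M$ groups of $j=\lceil n/M\rceil$ blocks. Then
\[
\omega_{R_nA}(M^{-1/\alpha})\le n^{-\theta}H_M\max_{i\le M}|(T_jA)_i|,
\]
where $H_M$ refers to the rescaled groups. By the Cauchy--Schwarz inequality the $L^r$ norm is at most $CKM^{\beta+\eps_0+1/(2r)-\theta}$, which tends to 0 as $M\to\infty$.
\end{proof}

\subsection{An upper bound for the exponent}

The next result will allow us to fit a large score into a short time and a narrow window.

\begin{theorem} \label{th:strict}
We have $\theta<\min\{1,1/\alpha\}$.
\end{theorem}

\begin{proof}
If $\theta=1$, then $L_n/n$ tends a.s.~to a constant $a>0$ by the subadditive ergodic theorem. With probability bounded away from 0, the last $n$ of the first $3n$ points lie below all of the first $n$. On this event $L_{3n}\le(2a+o_P(1))n$, a contradiction.

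Suppose now that $\alpha>1$ and $\theta\ge1/\alpha$. Consider the score $V(I)=\lambda(I\cap\cN)$. The successive times at which $X$ has moved by more than 1 form a renewal process, so $|V|$ has all moments. Hence $0<\kappa(V)<\infty$. Realize the scores $V_M=M^{-1/\alpha}T_MV$ on the same path as $V$. For given cuts, the contributions to $V_M(I)$ add up to the measure of a subset of $I\cap\cN$, which we call the covered set. Thus $V_M\le V$, while $\kappa(V_M)\ge\kappa(V)$ by (\ref{eq:kappa}).

Divide a window $J$ of positive length into consecutive closed intervals $J_1,\ldots,J_{8k}$ of length $h=\lambda(J)/(8k)$. We claim that
\begin{equation} \label{eq:gap}
\lim_{k\to\infty}\limsup_{M\to\infty}\p\{V_M(J)>\lambda(J)-h\}=0.
\end{equation}
On this event some covered set meets the interior of each $J_j$. If it occurs for infinitely many $M$, there are times $t_1\le\ldots\le t_{8k}\le1$ with $X_{t_j}\in J_j$ or $X_{t_j-}\in J_j$. Three disjoint intervals cannot share a time, so $t_8<t_{16}<\ldots<t_{8k}$. Therefore $X$ visits the closed $h$-neighborhoods of $J_8,J_{16},\ldots,J_{8k}$ in this order by time 1. They have length $3h$ and are separated by gaps of length $5h$.

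Starting in one of them, $X$ has a positive probability, independent of $h$, of staying within $h$ of its starting point until it jumps up by more than $13h$. By (\ref{eq:stable}) it then stays above the next neighborhood for a unit of time with probability at least $ch^{\alpha(1-\rho)}$. So the upper limit in (\ref{eq:gap}) is at most $(1-ch^{\alpha(1-\rho)})^{k-1}$. This tends to 0 because $\alpha(1-\rho)<1$.

Let $\eta<1$. Let $F$ be the event that $X^*\le D$ and $V_M(J)\le\eta-h$ for all grid intervals $J=[j\eta,(j+1)\eta]\subset[-D-1,D+1]$. By (\ref{eq:gap}), $\p\{F^c\}$ can be made arbitrarily small by choosing $D$, $h<\eta$ and $M$ in turn. Put $\delta=h/(2D+2)$. On $F$, if $I\cap\cN$ contains a grid interval, then $V_M(I)\le V(I)-h$ by (ii), so $(1+\delta)V_M(I)\le V(I)$. If it contains none, then $V(I)\le4\eta$, since the components of $\cN$ have length at least 2. In all cases
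\[
(1+\delta)V_M\le V+\delta\,[\,4\eta+|V|\one_{F^c}].
\]
Applying $\kappa$ gives $\kappa(V)\le\Gamma_r\|4\eta+|V|\one_{F^c}\|_r$. The right-hand side can be arbitrarily small, which contradicts $\kappa(V)>0$.
\end{proof}

\section{The limit} \label{sect:limit}

\subsection{Comparison of two scores}

We show that repeated concatenation makes any two scores nearly proportional. Since $R_MA\vee R_MB\le R_M(A\vee B)$, concatenation cannot increase $\kappa$ of the maximum. The next lemma says that there is a definite decrease unless one score nearly dominates the other. In the proof we plant a favorable configuration along optimal paths. Arguments of this kind were used to compare random metrics by van den Berg and Kesten \cite{BK} and by Gwynne and Miller \cite{GM}.

\begin{lemma} \label{lemma:gain}
Given $K$ and $\eps>0$, there are integers $k,M$ and a $\delta>0$ with the following property. If $A,B$ are $K$-regular scores on the same path, and
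\begin{equation} \label{eq:cross}
\|(R_kA-R_kB)^+\|_r\ge\eps,\qquad\|(R_kB-R_kA)^+\|_r\ge\eps,
\end{equation}
then $\kappa(R_MA\vee R_MB)\le\kappa(A\vee B)-\delta$.
\end{lemma}

\begin{proof}
Put $Z=R_MA\vee R_MB$ and $Z'=R_M(A\vee B)\ge Z$. We take $M=Qk$, where $Q$ is fixed in Step 3 and $k$ is chosen large at the end. All constants are uniform in $A,B$. Only $p_2$ and $\delta$ depend on $k$.

\smallskip\noindent
\emph{Step 1. Accessible windows.} We have $\E|R_nZ|\ge c_0$ for all $n,M$, with $c_0=c_0(K)>0$. By Lemma \ref{lemma:modulus} and the bound on $\|Z\|_{2r}$, there are integers $z,D,1/\eta$ such that for all large $M$
\[
\zeta=\omega_Z(2\eta)+|Z|\one\{|Z|>z\text{ or }X^*>D\}
\]
satisfies $\Gamma_r\|\zeta\|_r\le c_0/2$. Let $\cJ$ be the partition of $[-D-2,D+2]$ into windows of length $\eta$. By clipping,
\begin{equation} \label{eq:fat}
Z(I)\le[\zeta](I)+z\one\{|Z|\le z,\ |X_1|\le D,\ I\supset J\text{ for some }J\in\cJ\}.
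\end{equation}

Concatenate $n$ blocks with scores $Z_i$ and increments $\xi_i$. Let $\Phi_i$ be the supremum, over all cuts, of the total contribution of the blocks other than $i$. For $J\in\cJ$, call $(i,J)$ \emph{accessible} if $|\xi_i|\le D$ and there are cuts with $I_i\supset J$ for which the other blocks contribute at least $\Phi_i-z-1$. This event depends on block $i$ only through $\xi_i$.

Take cuts with total at least $|T_nZ|-1$. If the indicator in (\ref{eq:fat}) equals 1 for block $i$ and its window, then some $(i,J)$ is accessible. Hence the number $\nu_n$ of accessible pairs satisfies $|T_nZ|-1\le|T_n[\zeta]|+z\nu_n$, and so
\begin{equation} \label{eq:access}
\liminf_{n\to\infty}n^{-\theta}\,\E\nu_n\ge c_0/(2z).
\end{equation}

\noindent
\emph{Step 2. Two tests.} By (\ref{eq:cross}) and the bound in $L^{2r}$, with probability at least some $p_0>0$ there is a window on which $R_kA-R_kB>\eps/2$. The same holds with $A,B$ interchanged. Choose integers $z_1,D_1,1/h$ such that, for large $k$, with probability at least $1-p_0/2$ the rescaled path has $X^*\le D_1-2$, and both scores have total at most $z_1$ and $\omega(5h)\le\eps/8$.

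Clip the window to $[-D_1,D_1]$ and enlarge it to the nearest multiples of $h$. There are finitely many possible results. Hence there are deterministic windows $J_1,J_2\subset[-D_1,D_1]$ and events $F_1,F_2$, of probability at least some $p_1>0$, such that
\begin{equation} \label{eq:tests}
\begin{split}
R_kA(J_1)&\ge R_kB(J_1^+)+\eps/4\quad\text{on }F_1,\\
R_kB(J_2)&\ge R_kA(J_2^+)+\eps/4\quad\text{on }F_2.
\end{split}
\end{equation}
Here $J_l^+$ is the closed $4h$-neighborhood of $J_l$. On both events the two totals are at most $z_1$, and $|X_1|\le D_1$.

\smallskip\noindent
\emph{Step 3. A pattern.} For $J\in\cJ$ we construct an event $P_J$ for the $M$ original blocks that make up $Z$. In this step and the next, heights are divided by $k^{1/\alpha}$ and contributions by $k^\theta$. So $J$ becomes $Q^{1/\alpha}J$, and $Z$ becomes $Q^\theta Z$. A run of consecutive blocks has two \emph{values}, the totals of its concatenation for $A$ and for $B$. Its trace is the union of its sets $\cN_i$.

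Fix an integer $Q\ge3$ with $Q^{1/\alpha}\eta\ge4D_1+10h$. Choose $y_1,y_2,y_3$ with
\[
y_{l+1}-y_l=\lambda(J_l)+4h,\qquad[y_1-h,y_3+h]\subset Q^{1/\alpha}J.
\]
Divide the $M$ blocks into the following runs, where each $\bullet$ is a single block, called a \emph{link}:
\[
\bullet\ \text{stair 1}\ \bullet\ \text{test 1}\ \bullet\ \text{stair 2}\ \bullet\ \text{test 2}\ \bullet\ \text{stair 3},\ \text{filler}\ \bullet\ \bullet.
\]
The event $P_J$ consists of these requirements.
\begin{itemize}
\item Both values of each link are at most $\eps/32$.
\item Test $l$ has $k$ blocks and satisfies $F_l$. The left end of $J_l$, shifted by the starting point of the test, lies within $h$ of $y_l+2h$.
\item Both values of the filler, and the modulus of its increment, are at most $z_2$. By (\ref{eq:opbound}) we can fix $z_2$ so that this has probability at least $1/2$ for any run of at most $Qk$ blocks.
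\item Stair $l$ starts at distance less than $h/2$ from $y_l$, and its trace stays within $h/2$ of its starting point. Both its values exceed $z_3+Q^\theta(z+2)+\eps$, where $z_3=2z_1+z_2+\eps$.
\end{itemize}
The runs other than the stairs then contribute at most $z_3$ in total, for either score. We claim that for large $k$ there is a $p_2>0$ such that, for the increment $\xi$ of the path of $Z$,
\begin{equation} \label{eq:pattern}
\p\{P_J\mid\xi=x\}\ge p_2\quad\text{for almost all }x\in[-D,D].
\end{equation}

We first build a stair, in the original units. There are $c_1,D_2$ such that $\p\{|A|\ge c_1,X^*\le D_2\}\ge c_1$, and likewise for $B$. For some $D_3$, the event $\{X_1>3D_2+2,\,X^*\le D_3\}$ has positive probability. Take $j$ blocks of the first kind for $A$ and $j$ for $B$, each followed by a block of the last kind. The traces of the former $2j$ blocks lie one above the other. So both totals are at least $c_1j$, while the length and the height of the run are $O(j)$. We need $j$ of order $k^\theta$, which is $o(k)$ and $o(k^{1/\alpha})$ by Theorem \ref{th:strict}. Thus for large $k$ the stairs fit, and their probability has a positive lower bound depending on $k$.

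A link violates the bound on its values with probability at most $Ck^{-2r\theta}$, and $2r\theta>1+1/\alpha$. Each of the first five links must land in a prescribed interval. In the original units this has length at least $hk^{1/\alpha}$ and lies at distance $O(k^{1/\alpha})$. By (\ref{eq:stable}), the link does so and has admissible values with conditional probability at least $c/k$.

Let $g\le f$ be the density of the increment of a link, restricted to the event that its values are admissible. For $|x|=O(k^{1/\alpha})$ and large $k$,
\[
g*g(x)\ge f*f(x)-Ck^{-2r\theta}\ge ck^{-1-1/\alpha}.
\]
So the last two links produce any required endpoint with density bounded below. As $\xi$ has a bounded density, (\ref{eq:pattern}) follows. We now fix $k$.

\smallskip\noindent
\emph{Step 4. The gain in one pattern.} We show that on $P_J$, for every window $I$,
\begin{equation} \label{eq:localgain}
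Z(I)\ge Z(J)-z-2\quad\Longrightarrow\quad Z'(I)\ge Z(I)+Q^{-\theta}\eps/8.
\end{equation}
Suppose that $Z(I)=R_MA(I)$; the other case is the same, with test 1 in place of test 2. Take cuts in $Q^{1/\alpha}I$ whose $A$-total is within $\eps/16$ of the supremum $Q^\theta Z(I)$. The stairs lie one above the other in $Q^{1/\alpha}J$, so $Q^\theta Z(J)$ is at least the sum of their $A$-values. Our cuts fall short of this sum by at most $Q^\theta(z+2)+\eps/16$. By the lower bound on these values, every stair makes a positive contribution.

Consequently the first cut of stair $l$ is below $y_l+h$, and its last cut is above $y_l-h$. The cuts of test 2 therefore lie in $[y_2-h,y_3+h]$, which is contained in the shifted $J_2^+$.

Now clip the cuts of stair 2 from above at $y_2+h$, and those of stair 3 from below at $y_3-h$. Their contributions do not decrease. The first cut of stair 2 and the last cut of stair 3 do not move. Give test 2 the window $[y_2+h,y_3-h]$, which contains the shifted $J_2$, and use the score $B$ in that test. By (\ref{eq:tests}) we gain at least $\eps/4$, and we lose at most $\eps/16$ in the two adjacent links. The supremum for $A\vee B$ is thus at least $Q^\theta Z(I)+\eps/8$, which is (\ref{eq:localgain}).

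\smallskip\noindent
\emph{Step 5. Summation.} Return to the $n$ blocks of Step 1, and take cuts with total at least $|T_nZ|-1$. If $(i,J)$ is accessible, then
\[
\Phi_i+Z_i(I_i)\ge|T_nZ|-1\ge\Phi_i+Z_i(J)-z-2.
\]
So (\ref{eq:localgain}) applies whenever $P_J$ occurs in block $i$. Use the same cuts for $Z'$. Each block belongs to at most $\#\cJ$ accessible pairs. Conditioning on $\xi_i$ and on the other blocks, we obtain from (\ref{eq:pattern}) that
\[
\E|T_nZ'|\ge\E|T_nZ|-1+\frac{p_2\,\eps}{8Q^\theta\,\#\cJ}\,\E\nu_n.
\]
By (\ref{eq:access}), $\kappa(Z')\ge\kappa(Z)+\delta$ for some $\delta>0$. Finally, $\kappa(Z')=\kappa(A\vee B)$.
\end{proof}

\begin{lemma} \label{lemma:forget}
For each $K$, uniformly over pairs of $K$-regular scores on the same path,
\[
\Big\|\frac{R_nA}{\kappa(A)}-\frac{R_nB}{\kappa(B)}\Big\|_r\to0,\quad\text{as }n\to\infty.
\]
\end{lemma}

\begin{proof}
Changing $K$, we may assume that $\kappa(A)=\kappa(B)=1$. Let $\tau\in(0,1/2)$, $A'=(1-\tau)A$ and $\eps=\tau/(2\Gamma_r)$. All the scores $R_nA'$, $R_nB$ are $K'$-regular for some $K'$. Take $k,M,\delta$ from Lemma \ref{lemma:gain} for $K'$ and $\eps$. Since $\kappa(A'\vee B)\le2$, condition (\ref{eq:cross}) fails for the pair $(R_{M^j}A',R_{M^j}B)$ for some $j\le2/\delta$.

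Thus, with $q=kM^j$ and some $\zeta$ with $\|\zeta\|_r<\eps$,
\[
R_qB\le R_qA'+[\zeta]\qquad\text{or}\qquad R_qA'\le R_qB+[\zeta].
\]
The first alternative gives $1\le1-\tau+\Gamma_r\eps$ by (\ref{eq:kappa}), which is false. So the second holds. Apply $R_{\lfloor n/q\rfloor}$ to it, and bound the contributions of the fewer than $q$ remaining blocks by their totals. This yields
\[
\|(R_nA'-R_nB)^+\|_r\le\Gamma_r\eps+qKn^{-\theta}.
\]
Here $q$ is bounded in terms of $K$ and $\tau$, and $\|R_nA-R_nA'\|_r\le\tau\Gamma_rK$. Interchange $A$ and $B$, and let $n\to\infty$ and then $\tau\to0$.
\end{proof}

\subsection{The stable walk}

Realize all the scores $G_n=R_nG$ on one path $(X_t)_{t\le1}$. Then $n^\theta G_n([a,b])$ is the length of the longest increasing subsequence of $X_0,X_{1/n},\ldots,X_{(n-1)/n}$ with values in $(a,b]$. Put $\kappa_0=\kappa(G)\in(0,\infty)$.

\begin{theorem} \label{th:stable}
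There is a score $\cL$, measurable with respect to the path, such that $\|G_n-\kappa_0\cL\|_s\to0$ for every $s\ge1$. The variable $W=|\cL|$ has mean 1, is a.s.~positive, and has unbounded support. In particular, for the stable walk
\[
L_n/n^\theta\dto\kappa_0W,
\]
with convergence of all moments. Furthermore $R_n\cL=\cL$, and for each $K$, uniformly over $K$-regular scores,
\begin{equation} \label{eq:attract}
\|R_nA-\kappa(A)\cL\|_r\to0.
\end{equation}
\end{theorem}

\begin{proof}
The scores $G_k$ are $K$-regular with one $K$. They satisfy $\kappa(G_k)=\kappa_0$ and, pathwise, $R_nG_k=G_{nk}$. Lemma \ref{lemma:forget} for the pairs $(G,G_k)$ gives $\sup_k\|G_n-G_{nk}\|_r\to0$. Since
\[
\|G_n-G_k\|_r\le\|G_n-G_{nk}\|_r+\|G_{nk}-G_k\|_r,
\]
the sequence is Cauchy. A subsequence converges a.s., uniformly in the window, so the limit $\kappa_0\cL$ is a score. As $r$ was arbitrary, the convergence holds in every $L^s$, and $\E W=1$.

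By (\ref{eq:opbound}) and $A\le B+[\,|A-B|\,]$, the map $R_n$ is Lipschitz for $\|\cdot\|_r$. Letting $k\to\infty$ in $R_nG_k=G_{nk}$ gives $R_n\cL=\cL$. Lemma \ref{lemma:forget} for $(A,G)$ gives (\ref{eq:attract}).

From $\cL=R_2\cL$ we have $\p\{W=0\}\le\p\{W=0\}^2$, so $W>0$ a.s. Finally, the stair of Step 3 shows that $W=|R_{4j}\cL|\ge c_1j(4j)^{-\theta}$ with positive probability for every $j$. Since $\theta<1$, the support is unbounded.
\end{proof}

\subsection{The domain of attraction}

Now let the walk be arbitrary, subject to (\ref{eq:doa}). Its steps may have atoms. Here $L_n$ may be defined with either strictly or weakly increasing subsequences; the proofs of (\ref{eq:mom}) and Lemma \ref{lemma:record} apply to both.

\begin{theorem} \label{th:doa}
Under (\ref{eq:doa}), $\E L_n$ is regularly varying with index $\theta$, and
\[
\Big((S_{\lfloor nt\rfloor}/b_n)_{t\le1},\ L_n/\E L_n\Big)\dto\big((X_t)_{t\le1},\ W\big).
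\]
All moments of $L_n/\E L_n$ converge.
\end{theorem}

\begin{proof}
The sequence $b_k$ is regularly varying with index $1/\alpha$, and the rescaled paths converge to $X$ in the $J_1$ topology \cite{S}. Let $m(k)A_k([a,b])$ be the length of the longest increasing subsequence of $S_0/b_k,\ldots,S_{k-1}/b_k$ with values in $(a,b]$. In the weak case use $[a,b]$ instead. Then $A_k$ satisfies (i) and (ii), $\E|A_k|=1$, and all moments of $|A_k|$ are bounded.

Fix $n$, and cover the first $k$ points by $n$ groups of $j=\lceil k/n\rceil$ points. Let $L^{(i)}$ be the maximal length in group $i$. By Skorokhod's representation we may assume that $(S_{\lfloor jt\rfloor}/b_j)_{t\le n}$ converges a.s.~to $X$, which is continuous at the integers. Then eventually the rescaled points of group $i$ lie in $\cN_i$, and
\[
\omega_{A_k}(n^{-1/\alpha}/2)\le H_n\max_{i\le n}L^{(i)}/m(k).
\]
Note that $m(k)\ge m(nj)-n$ and $m(j)\to\infty$. By (\ref{eq:mom}) and Lemmas \ref{lemma:record} and \ref{lemma:visits}, the right-hand side has expectation at most $Cn^{\gamma-\rho}$ for large $k$.

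Moving the ends of a window by at most $\eta$ changes $A_k$ by at most $2\omega_{A_k}(\eta)$. So the $A_k$ are asymptotically equicontinuous in probability, and by clipping only windows in a compact set matter. Every subsequence therefore has a further subsequence along which $A_k$ converges in law for the uniform norm, jointly with the path. Each limit is a continuous score with $\E|A|=1$, and it is $K$-regular with a fixed $K$.

Let $A$ be such a limit. Fix $n$, now put $j=\lfloor k/n\rfloor$, and pass to a further subsequence along which $A_j$ converges to some $A'$. The maximal lengths for $nj$ points are obtained exactly by concatenating those of $n$ independent groups of $j$ points. The remaining points number fewer than $n$, and $b_k/b_j\to n^{1/\alpha}$. By the continuous mapping theorem and uniform integrability,
\begin{equation} \label{eq:ratio}
m(k)/m(j)\to\E|T_nA'|,
\end{equation}
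and $A$ has the law of $R_nA'/\E|R_nA'|$, jointly with the paths. By (\ref{eq:attract}), $\|A-\cL\|_r$ is bounded by a quantity that tends to 0 as $n\to\infty$. Hence $A=\cL$, which proves the convergence.

It follows that $A'=\cL$ as well, so (\ref{eq:ratio}) gives $m(nj)/m(j)\to n^\theta$ for every $n$. As $m$ is monotone, it is regularly varying with index $\theta$.
\end{proof}

Three consequences are worth noting. The variance of $L_n$ is asymptotic to a positive multiple of $(\E L_n)^2$. Strictly and weakly increasing subsequences have the same exponent and the same limit law. Finally,
\begin{equation} \label{eq:as}
\log L_n/\log n\to\theta\quad\text{a.s.}
\end{equation}
The upper bound in (\ref{eq:as}) follows from (\ref{eq:mom}) and the Borel--Cantelli lemma. For the lower bound put $j=\lfloor n^{1-\eps}\rfloor$. By (\ref{eq:mom}) we have $\p\{L_j\ge m(j)/2\}\ge c$. Hence $\p\{L_n<m(j)/2\}\le(1-c)^{\lfloor n/j\rfloor}$, which is summable.

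\begin{remark}
Theorem \ref{th:stable} excludes a logarithmic correction for stable walks. For the other walks in the domain of attraction we do not identify the slowly varying factor of $\E L_n$.
\end{remark}

\section{The ultra-fat tailed walk} \label{sect:ultra}

Give the steps i.i.d.~continuous ranks and independent signs, each positive with probability $p\in(0,1)$. For $i<j$ declare $S_i<S_j$ if the step of highest rank among the steps $i+1,\ldots,j$ is positive, and $S_i>S_j$ otherwise. For $p=1/2$ this is the walk of \cite{PP}.

The recursive separable permutations $\sigma_1,\sigma_2,\ldots$ of \cite{FRL} start from a single point. At each stage a uniformly chosen point is replaced by two points, adjacent in position and in value, which are increasing with probability $p$. The order pattern of $S_0,\ldots,S_{n-1}$ has the law of $\sigma_n$. Indeed, the step of lowest rank has a uniform position, and its two ends compare in the same way with all other points. Contracting that step proves the assertion by induction. Let $\ell_n$ be the length of the longest increasing subsequence of $\sigma_n$, so that $\ell_n$ has the law of $L_n$.

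\begin{theorem} \label{th:ultra}
For each $p\in(0,1)$ there are a $\vartheta\in(0,(1+p)/2]$ and a positive, nonconstant random variable $Y$ such that $\ell_n/n^\vartheta\to Y$ in every $L^s$, $s\ge1$. For the ultra-fat tailed walk,
\[
L_n/n^\vartheta\dto Y\qquad\text{and}\qquad\log L_n/\log n\to\vartheta\quad\text{a.s.}
\]
\end{theorem}

\begin{proof}
Let each point split at rate 1, and let $N_t$ be the number of points at time $t$. This is a Yule process independent of $(\sigma_n)$. The variable $N_t$ is geometric with mean $e^t$, and $e^{-t}N_t$ tends a.s.~to an exponential variable $E$.

A score is now just a random variable $A\ge0$. Give the points at time $t$ independent weights distributed as $A$, and let $T_tA$ be the largest weight of an increasing subsequence. By the branching property $T_{t+s}=T_tT_s$. Put $\Lambda_t=T_t1=\ell_{N_t}$ and $m(t)=\E\Lambda_t$. As the geometric law has no memory, (\ref{eq:nbu}) and (\ref{eq:mom}) hold for $\Lambda_t$.

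\smallskip\noindent
\emph{The exponent.} Jensen's inequality gives $\E T_tA\ge m(t)\E A$, and so $m(t+s)\ge m(t)m(s)$. Thus $\vartheta=\lim t^{-1}\log m(t)$ exists, and it is positive because $m(1)>1$. Let $r>1/\vartheta$ and $\|A\|_r\le1$. Separating the weights larger than $z$, we have $T_wA\le z\Lambda_w+\zeta$. By Rosenthal's inequality, for $z$ large depending on $w$,
\[
\|\zeta\|_r\le C_r(e^{w/r}+\|N_w\|_rz^{1-r})\le2C_re^{w/r}.
\]
Fix $w$ so that this is at most $m(w)/2$. With $\mu$ defined as before,
\[
\mu(t+w)\le\tfrac12m(w)\mu(t)+Cm(t+w).
\]
Since $\mu(t)\le\|N_t\|_r$ is bounded on $[0,w]$, it follows that $\mu\le Cm$. Hence $m(t+s)\le Cm(t)m(s)$, and $m(t)$ and $\mu(t)$ are both of exact order $e^{\vartheta t}$. Put $R_t=e^{-\vartheta t}T_t$, and define $\kappa$ and regularity as before. Then (\ref{eq:kappa}) holds, and the scores $R_tA$ are again uniformly regular.

Conditioning on the first split shows that the right derivative of the continuous function $m$ is $m(t)-(1-p)\E\min\{\Lambda_t,\Lambda_t'\}$, where $\Lambda_t'$ is an independent copy. It is proved in \cite{PP} that two independent nonnegative integer variables satisfying (\ref{eq:nbu}), with means $a$ and $b$, have expected minimum at least $ab/(a+b+1)$. Therefore $\vartheta\le1-(1-p)/2$.

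\smallskip\noindent
\emph{Comparison.} Let $A,B$ be $K$-regular, with $\|(A-B)^+\|_r\ge\eps$ and $\|(B-A)^+\|_r\ge\eps$. Put $Z=R_1A\vee R_1B$ and $Z'=R_1(A\vee B)$. We show that $\kappa(Z')\ge\kappa(Z)+\delta$, where $\delta=\delta(K,\eps)>0$.

Choose $z=z(K)$ such that $\E R_t(Z\one\{Z>z\})\le\E R_tZ/2$ for all $t$. Let $\Phi_i$ be the optimal $Z$-weight at time $t$ when point $i$ is given weight 0. Call $i$ accessible if it belongs to an increasing subsequence whose other points weigh at least $\Phi_i-z$. This event is independent of $(Z_i,Z_i')$. Every point of an optimal subsequence with $Z_i\le z$ is accessible, so the expected number of accessible points is at least $ce^{\vartheta t}$. An accessible point with $Z_i>z$ belongs to every optimal subsequence.

Consider the event that $\sigma_{N_1}$ is increasing, one of its points has $A-B\ge\eps/2$, another has $B-A\ge\eps/2$, and the total $A$-weight exceeds $e^\vartheta z$. Its probability is bounded below in terms of $K$ and $\eps$. On this event $Z>z$ and $Z'\ge Z+e^{-\vartheta}\eps/2$. Evaluating $Z'$ on a $Z$-optimal subsequence gives $\E T_tZ'\ge\E T_tZ+\delta e^{\vartheta t}$, as required.

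\smallskip\noindent
\emph{Convergence.} This replaces Lemma \ref{lemma:gain}. The proof of Lemma \ref{lemma:forget} now applies along the times $j\le2/\delta$, with no remainder term. For the pairs $(1,e^{-\vartheta s}\Lambda_s)$ it shows that $e^{-\vartheta t}\Lambda_t$ is Cauchy in $L^r$. Its limit $Y'$ has positive mean and the same law as $R_1Y'$. So $\pi=\p\{Y'=0\}<1$ satisfies $\pi=\E\pi^{N_1}$, and hence $\pi=0$.

Let $\tau_n$ be the time at which $N_t$ reaches $n$. Then $\ell_n=\Lambda_{\tau_n}$ and $\tau_n-\log n\to-\log E$ a.s. As $\Lambda_t$ is nondecreasing, we may enclose $\tau_n$ in a fine finite grid around $\log n$, and conclude that $\ell_n/n^\vartheta\to Y=Y'E^{-\vartheta}$ in probability. Tightness and (\ref{eq:nbu}) give uniform exponential tails, and so convergence in every $L^s$.

If the step of highest rank is positive, the maximal lengths on its two sides add up, as noted in \cite{PP}. So with probability $p$ the limit is distributed as $U^\vartheta Y_1+(1-U)^\vartheta Y_2$, where $U$ is uniform on $(0,1)$, $Y_1,Y_2$ are copies of $Y$, and all three are independent. Since $\vartheta<1$, $Y$ cannot be constant. The almost sure statement is proved in the same way as (\ref{eq:as}).
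\end{proof}

For $p=1/2$, Theorem \ref{th:ultra} and the lower bound of \cite{PP} give $0.690\le\vartheta\le3/4$. The numerical estimate in \cite{M20} is $0.716$.

\end{document}
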